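# On the generic absence of breathers of NLS in 2D

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for a Baire generic nonlinearity, the translation invariant Nonlinear Schrödinger equation (NLS) in 2D has no exponentially localized time periodic solutions besides the standing waves. No smallness, symmetry or spectral hypothesis is made, and the exceptional nonlinearities have infinite codimension. The main step is a Fermi Golden Rule at arbitrary amplitude, which we read off from the tail of the solution.

## §1 Introduction

We study the NLS
$$iu_t+\Delta u+\beta(|u|^2)u=0,\qquad (t,x)\in\mathbb R\times\mathbb R^2. \tag{1.1}$$
For a fixed $\gamma>0$ the nonlinearity satisfies:

**(H1)** $\beta\in C^\infty((0,\infty),\mathbb R)$;

**(H2)** $s^k\beta^{(k)}(s)=o(s^\gamma)$ as $s\to0$, for every $k\ge0$.

These functions form a Fréchet space $\mathcal B_\gamma$, with seminorms $\sup_{0<s\le R}s^{k-\gamma}|\beta^{(k)}(s)|$. For $\gamma<1$ it contains every $\beta\in C^\infty([0,\infty),\mathbb R)$ with $\beta(0)=0$. The intersection $\mathcal B_\infty=\bigcap_\gamma\mathcal B_\gamma$ consists of the smooth functions flat at $0$, with the $C^\infty_{loc}$ topology.

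We consider distributional solutions such that:

**(H3)** $u(t+T,x)=e^{i\vartheta}u(t,x)$ for some $T>0$ and $\vartheta\in\mathbb R$;

**(H4)** $|u(t,x)|\le Ce^{-c|x|}$ for some $C,c>0$.

Such a solution is a *breather* if it is not a standing wave $e^{i\omega t}\phi(x)$. Our result is:

**Theorem 1.1.** *Let $0<\gamma\le\infty$. For all $\beta$ in a dense $G_\delta$ subset of $\mathcal B_\gamma$, every solution of (1.1) satisfying (H3)–(H4) is a standing wave. Moreover, for every $d$, no member of a generic $C^1$ family $[0,1]^d\to\mathcal B_\gamma$ has a breather.*

In particular, for generic $\beta$, an exponentially localized rotating wave $e^{i\omega t}v(r,\theta+\Omega t)$ with $\Omega\ne0$ has $v=e^{im\theta}v(r)$. So the azimuthons of [DSK] are not exact solutions in this class. By Galilean invariance there are no travelling breathers either.

Cuccagna & Tarulli [CT] prove asymptotic stability of ground states of (1.1), in the line of [BP,CM]. They assume the Fermi Golden Rule (FGR), which says that a small oscillation of a ground state must radiate. Whether oscillations of any size must radiate is a basic question behind the soliton resolution conjecture, see [T]. The answer depends on the equation, since the cubic NLS in 1D has breathers [SY].

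Sigal [Si] introduced the nonlinear FGR to show that periodic and quasiperiodic solutions of linear equations are destroyed by generic small nonlinear perturbations; see also Soffer & Weinstein [SW]. Denzler [D1,D2] and Birnir, McKean & Weinstein [BMW] proved nonpersistence results for the explicit sine-Gordon breathers. Gomide, Guardia, Seara & Zeng [GGSZ] exclude small single bump breathers for generic analytic odd Klein–Gordon equations in 1D. For NLS, Alejo & Corcho [AC] use virial identities to exclude breathers of pure power equations in certain ranges of mass and energy. Comech [Co] shows that, for a class of algebraic nonlinearities, solutions with bounded time spectrum are standing waves. To our knowledge, the generic absence of breathers of arbitrary size was not known for (1.1).

Theorem 1.1 falls short of soliton resolution: it does not treat aperiodic solutions, and (H4) is an assumption. Nor does it decide the question for a prescribed $\beta$.

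There are two difficulties. Nothing is known about the shape of a large breather. Also, only a function of $|u|^2$ can be varied, so perturbations cannot be localized in $x$ or $t$. Most of the paper is devoted to the following form of the FGR. Here $\mathcal K_M(\beta)$ is a compact class of breathers, and $Y$ is the space of perturbations of $\beta$ under which a breather persists to first order. Both are defined in §2.

**Proposition 1.2.** *Fix $M$ and $\gamma<\infty$. Let $\beta_N$ be real polynomials which, for every $\gamma'<\infty$, eventually belong to $\mathcal B_{\gamma'}$ and converge there. Choose an element of $\mathcal K_M(\beta_N)$ for each $N$. Then the codimension in $\mathcal B_\gamma$ of the corresponding space $Y$ tends to $\infty$ with $N$.*

The proof tests the perturbations $|u|^{2z}u$. The slowest decaying harmonic of the breather has an angular profile at infinity. If this profile has no zeros, the FGR integrals have singularities at explicit nonreal values of $z$, while any bounded region contributes only real poles. If the profile has a zero, noninteger powers radiate at large angular momentum.

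Several ideas come from elsewhere. Obstructions to persistence are detected through complex singularities in [D1,BMW], where the breather is explicit. Our second case is in the spirit of [BPS]. The argument in §4 is a Lipschitz version of transversality with index $-\infty$, see [He].

We use the following notation. We set $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $x=re_\theta$, with $e_\theta=(\cos\theta,\sin\theta)$. A function on $\mathbb T\times\mathbb R^2$ is expanded in harmonics as $w=\sum_je^{ij\tau}w_j(x)$. For $a\in\mathbb R$,
$$\|w\|_{H^s_a}=\|e^{a\langle x\rangle}w\|_{H^s(\mathbb T\times\mathbb R^2)},\qquad L^2_a=H^0_a,$$
and similarly on $\mathbb R^2$. The Bessel, Macdonald and Hankel functions are $J_m$, $K_m$ and $H^\pm_m$. Thus $2J_m=H_m^++H_m^-$, and $H^\pm_m(r)\sim c^\pm_mr^{-1/2}e^{\pm ir}$ as $r\to\infty$.

## §2 Linearization and set up

From now on $\gamma<\infty$, unless otherwise stated. A solution with (H3) can be written as $u=e^{i\omega t}U(\lambda t,x)$, with $\lambda>0$ and $U$ defined on $\mathbb T\times\mathbb R^2$. Equation (1.1) becomes
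$$PU=F(U),\qquad P=-\Delta+\omega-i\lambda\partial_\tau,\qquad F(U)=\beta(|U|^2)U. \tag{2.1}$$
On the $j$-th harmonic, $P$ acts as $-\Delta+\omega_j$, where $\omega_j=\omega+j\lambda$. When $\omega_j>0$ we set $\kappa_j=\sqrt{\omega_j}$. By (H2), $F\in C^1(\mathbb C)$ and $|F'(u)|\lesssim|u|^{2\gamma}$ on bounded sets. Convergence in $\mathcal B_\gamma$ implies convergence of $F$ in $C^1_{loc}$.

For $M\in\mathbb N$, let $\mathcal K_M(\beta)$ be the set of solutions $(\omega,\lambda,U)$ of (2.1) with
$$|\omega|\le M,\quad M^{-1}\le\lambda\le M,\quad |U|\le Me^{-|x|/M},\quad \inf_j\|U-e^{ij\tau}U_j\|_{L^2}\ge M^{-1}. \tag{2.2}$$
A breather has at least two nonzero harmonics, so it belongs to some $\mathcal K_M(\beta)$.

The linearization at $U$ is the $\mathbb R$-linear operator
$$Lw=Pw-V_1w-V_2\bar w,\qquad V_1=\beta(|U|^2)+\beta'(|U|^2)|U|^2,\quad V_2=\beta'(|U|^2)U^2.$$
We set
$$Y=\{g\in\mathcal B_\gamma:\ Lw=g(|U|^2)U\text{ for some }a>0\text{ and some }w\in L^2_a\}.$$
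With $P^t=-\Delta+\omega+i\lambda\partial_\tau$, the complexified adjoint system for $\Psi={}^t(\psi,\tilde\psi)$ is
$$\begin{pmatrix}P&0\\0&P^t\end{pmatrix}\Psi=V\Psi,\qquad V=\begin{pmatrix}V_1&V_2\\ \bar V_2&V_1\end{pmatrix}. \tag{2.3}$$

**Lemma 2.1.** *If $\Psi$ solves (2.3) and belongs to $H^2_{-a}$ for all $a>0$, then*
$$\Lambda_\Psi(g)=\int_{\mathbb T\times\mathbb R^2}g(|U|^2)(\bar U\psi+U\tilde\psi)\,d\tau\,dx$$
*vanishes for all $g\in Y$.*

*Proof.* We have $\Lambda_\Psi(g)=\int(\overline{Lw}\,\psi+Lw\,\tilde\psi)$. The weights allow integration by parts, and (2.3) gives $0$. ∎

## §3 Weighted estimates for $P$

In this section $\omega$ and $\lambda$ satisfy the bounds in (2.2). The four lemmas are proved in §8.

**Lemma 3.1.** *(a) Let $0\le a<b$ and $s\ge0$. There is $C=C(a,b,s,M)$ such that, if $w\in L^2_b$ and $Pw\in H^s_b$, then*
$$\|w\|_{H^{s+1/2}_a}\le C\|Pw\|_{H^s_b}.$$
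*(b) If $w\in L^2_b$ for all $b$ and $|Pw|\le Ce^{-|x|}|w|$, then $w=0$.*

**Lemma 3.2.** *Let $(-\Delta+\nu)v=f$ in $\mathbb R^2$, with $\nu\in\mathbb R$, $v\in L^2_a$, $f\in L^2_b$ and $a,b>0$. If $0<\nu<b^2$, assume also that*
$$\int e^{\sqrt\nu\,e_\theta\cdot y}f(y)\,dy=0\quad\text{for all }\theta.$$
*Then $v\in L^2_{b'}$ for all $b'<b$.*

**Lemma 3.3.** *(a) For $\beta$ in a bounded subset of $\mathcal B_\gamma$, the functions $U$ occurring in $\mathcal K_M(\beta)$ are bounded in $H^1_a$ for each $a<1/M$.*

*(b) If $\beta_N\to\beta$, any sequence of elements of $\mathcal K_M(\beta_N)$ has a subsequence converging in $\mathbb R^2\times L^2$ to an element of $\mathcal K_M(\beta)$.*

**Lemma 3.4.** *If $\beta$ is a polynomial and $(\omega,\lambda,U)\in\mathcal K_M(\beta)$, then $U\in H^s_a$ for all $s$ and all $a<1/M$, and $U$ is real analytic on $\mathbb T\times\mathbb R^2$.*

## §4 Proof of Theorem 1.1

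In this section we assume Proposition 1.2. By Baire's theorem, Theorem 1.1 follows from the next statement, in which $d=0$ corresponds to a single nonlinearity.

**Theorem 4.1.** *Let $0<\gamma\le\infty$, $M\in\mathbb N$, $d\ge0$ and $I=[0,1]^d$. The set of $b\in C^1(I,\mathcal B_\gamma)$ such that $\mathcal K_M(b(\sigma))=\emptyset$ for all $\sigma\in I$ is open and dense.*

Openness follows from Lemma 3.3(b). We prove density.

### §4.1 Reduction to polynomials

By (H2), $C_0^\infty(0,\infty)$ is dense in $\mathcal B_\gamma$. Using Bernstein polynomials in $\sigma$, we see that the finite sums
$$b_\infty(\sigma)=\sum_i\phi_i(\sigma)\beta_i,\qquad \phi_i\in C^1(I),\quad\beta_i\in C_0^\infty(0,\infty),$$
are dense in $C^1(I,\mathcal B_\gamma)$. The topology of $\mathcal B_\infty$ is generated by those of the $\mathcal B_\gamma$, so the case $\gamma=\infty$ follows from the case $\gamma<\infty$.

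Fix $b_\infty$. Replace each $\beta_i$ by $s^Np_{i,N}(s)$, where the polynomial $p_{i,N}$ is sufficiently close to $s^{-N}\beta_i$ in $C^N([0,N])$. This gives families of polynomials $b_N$ converging to $b_\infty$ in $C^1(I,\mathcal B_{\gamma'})$ for every $\gamma'<\infty$.

Set $\mu=\min(1,\gamma)/(4M)$. For an element of $\mathcal K_M(b_N(\sigma))$, let $Z$ be the kernel of $L$ in $L^2_\mu$. We have $|V|\le Ce^{-2\mu|x|}$ uniformly, so Lemma 3.1(a) gives
$$\|w\|_{H^{1/2}_{\mu/2}}\le C\|w\|_{L^2}\qquad\text{for }w\in Z.$$
The embedding $H^{1/2}_{\mu/2}\subset L^2$ is compact. Hence $\dim_{\mathbb R}Z\le D$, with $D$ independent of large $N$, of $\sigma$ and of the element.

By Proposition 1.2 and compactness of $I$, for all large $N$ we have
$$\operatorname{codim}Y\ge D+d+3\quad\text{at every element of }\bigcup_{\sigma\in I}\mathcal K_M(b_N(\sigma)). \tag{4.1}$$
Fix such an $N$ and write $b=b_N$. It is enough to find arbitrarily small $g\in\mathcal B_\gamma$ such that $\mathcal K_M(b(\sigma)+g)=\emptyset$ for all $\sigma$.

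### §4.2 A dimension count

Let $\mathcal X$ be the set of $X=(g,\sigma,\omega,\lambda,U)$ with $(\omega,\lambda,U)\in\mathcal K_M(b(\sigma)+g)$. We use the $L^2$ topology for $U$. The subset $\mathcal X_0$ where $g=0$ is compact.

Given $X_0\in\mathcal X_0$, by (4.1) there is a subspace $G\subset\mathcal B_\gamma$ of dimension $D+d+3$ with $G\cap Y=\{0\}$. Fix a norm on $G$. Let $\Pi$ be the real $L^2$-orthogonal projection on $Z$, and set
$$\pi(X)=(\sigma,\omega,\lambda,\Pi U).$$
The map $\pi$ takes values in a space of dimension at most $D+d+2$.

**Lemma 4.2.** *There are a closed neighborhood $\mathcal U$ of $X_0$ in $\mathcal X$ and a constant $C$ such that*
$$|g-g'|\le C|\pi(X)-\pi(X')|$$
*whenever $X,X'\in\mathcal U$ and $g-g'\in G$.*

*Proof.* Otherwise there are sequences $X,X'\to X_0$ with $0\neq g-g'\in G$ and $|\pi(X)-\pi(X')|=o(\delta)$, where
$$\delta=|g-g'|+\|U-U'\|_{L^2}.$$
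With $P$ and $F$ those of $X$, we have
$$\begin{aligned}P(U-U')={}&F(U)-F(U')+\big(g-g'+b(\sigma)-b(\sigma')\big)(|U'|^2)U'\\&-(\omega-\omega')U'+i(\lambda-\lambda')\partial_\tau U'.\end{aligned}$$
Here $|F(U)-F(U')|\le Ce^{-2\mu|x|}|U-U'|$. By Lemma 3.3(a), the right hand side is $O(\delta)$ in $L^2_{2\mu}$. So $(U-U')/\delta$ is bounded in $H^{1/2}_\mu$.

Along a subsequence, $(U-U')/\delta\to w$ in $L^2$ with $w\in L^2_\mu$, and $(g-g')/\delta\to\dot g\in G$. The limits satisfy
$$|\dot g|+\|w\|_{L^2}=1,\qquad\Pi w=0,\qquad Lw=\dot g(|U|^2)U,$$
where $L$ and $U$ are now those of $X_0$. Thus $\dot g\in G\cap Y$, so $\dot g=0$. Then $w\in Z$, so $w=\Pi w=0$. This is a contradiction. ∎

*Conclusion of the proof of Theorem 4.1.* If $\mathcal X_0=\emptyset$, take $g=0$. Otherwise cover $\mathcal X_0$ by the interiors of finitely many neighborhoods $\mathcal U_i$ as above, with spaces $G_i$. Set $\widehat G=\sum_iG_i$, and let $A_i$ be the set of $g\in\widehat G$ occurring in some $X\in\mathcal U_i$. It is closed by Lemma 3.3(b).

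By Lemma 4.2, each slice of $A_i$ parallel to $G_i$ is a Lipschitz image of a subset of $\mathbb R^{D+d+2}$. So the slices have measure zero, and by Fubini $A_i$ has measure zero in $\widehat G$. By Lemma 3.3(b), every $X\in\mathcal X$ with $g$ small lies in some $\mathcal U_i$. Hence almost every small $g\in\widehat G$ has the required property. ∎

## §5 The far field of a breather

Sections 5–7 contain the proof of Proposition 1.2. We mostly omit the index $N$, and write $F_j$ for the harmonics of $F(U)$.

By the hypothesis on $\beta_N$ and by (2.2), for every $A$ and all large $N$,
$$|F(U)|+|V|\le C_Ae^{-A|x|}, \tag{5.1}$$
with $C_A$ independent of $N$. The order of vanishing of $\beta_N$ at $0$ tends to $\infty$. So by Lemma 3.4 all derivatives of $F(U)$ and $V$ satisfy the same bound, with constants depending on $N$ and on the derivative.

If $\omega_j>0$, then $U_j=\frac1{2\pi}K_0(\kappa_j|\cdot|)*F_j$. For large $N$ we define its *profile*
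$$f_j(\theta)=(8\pi\kappa_j)^{-1/2}\int e^{\kappa_je_\theta\cdot y}F_j(y)\,dy,$$
which is real analytic.

It suffices to prove that every subsequence has a further subsequence along which $\operatorname{codim}Y\to\infty$. So we assume that $(\omega,\lambda,U)$ converges as in Lemma 3.3(b), and call $U_\infty$ the limit of $U$. By a diagonal argument we also assume that, for each $j$, the statement "$\omega_j>0$ and $f_j\not\equiv0$" is eventually true or eventually false. Let $S$ be the set of $j$ for which it is eventually true. By (2.2), $S$ is bounded below.

**Lemma 5.1.** *$S$ has at least two elements.*

*Proof.* Suppose $S\subset\{j_0\}$, and fix $A>0$. By Lemma 3.2, any given finite set of harmonics $U_j$ with $j\ne j_0$ lies in $L^2_{A+1}$ for large $N$. By Lemma 3.1(a) and (5.1), the corresponding sum of the $e^{ij\tau}U_j$ is bounded in $L^2_A$, independently of $N$ and of the finite set.

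Passing to the limit, we obtain that
$$w=U_\infty(\tau+h,x)-e^{ij_0h}U_\infty(\tau,x)$$
belongs to $L^2_A$ for all $A$ and $h$. It is the difference of two solutions of the limit equation, whose nonlinearity lies in $\mathcal B_\infty$. So $|Pw|\le Ce^{-|x|}|w|$, and $w=0$ by Lemma 3.1(b). Then $U_\infty$ has only one harmonic, contrary to (2.2). ∎

Replacing $U$ by $e^{-ij_0\tau}U$ and $\omega$ by $\omega_{j_0}$, with $j_0=\min S$, does not change $Y$. So we assume $\min S=0$, and set
$$\kappa=\kappa_0,\qquad\delta_j=\kappa_j-\kappa\quad(j\geq0).$$
For $j\ge1$ we have $\delta_j\ge\delta_1\ge c>0$, uniformly in $N$.

**Lemma 5.2.** *Fix a large $K$ and set $S_K=\{j\in S:\kappa_j<K+1\}$. For each sufficiently large $N$,*
$$U=\sum_{j\in S_K}e^{ij\tau}U_j+O(e^{-Kr}). \tag{5.2}$$
*For $j\in S_K$ there is an asymptotic expansion as $r\to\infty$, differentiable term by term,*
$$B_j:=r^{1/2}e^{\kappa_jr}U_j\sim\sum_{p\ge0}r^{-p}f_{j,p}(\theta), \tag{5.3}$$
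*where*
$$f_{j,0}=f_j,\qquad f_{j,p+1}=-\frac{\big(\partial_\theta^2+(p+\frac12)^2\big)f_{j,p}}{2\kappa_j(p+1)}. \tag{5.4}$$

*Proof.* Take $N$ so large that (5.1) holds with $A=10K$. Only finitely many $j$ can have $0<\omega_j<(K+1)^2$. So for large $N$, Lemma 3.2 with $b=K+1$ applies to every $j\notin S_K$. Lemma 3.1(a), applied to finite sums, puts the remainder in (5.2) in $L^2_{K+1/2}$. Interpolation with the bounds of Lemma 3.4 gives the pointwise estimate.

In $K_0(\kappa_j|\cdot|)*F_j$, the region $|y|>r/4$ is exponentially smaller than $e^{-\kappa_jr}$. In the region $|y|\le r/4$, use the asymptotic series of $K_0$ and expand $|re_\theta-y|$ in $1/r$. This gives (5.3), and the same argument applies to derivatives. Finally,
$$\big(\partial_r^2-2\kappa_j\partial_r+r^{-2}(\partial_\theta^2+\tfrac14)\big)B_j$$
is exponentially small, which gives (5.4). ∎

By (5.3) and (2.2), $\kappa\ge1/M$. We now select harmonics in which a single monomial dominates.

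**Lemma 5.3.** *There is an infinite set $\mathcal N$ of integers $n=lj_*$, with $l\ge1$ and $j_*\in S\setminus\{0\}$, independent of $N$ and with the following property. If $j_1,\dots,j_p\in S\setminus\{0\}$ and $\sum\pm j_i=n$, then*
$$\sum_i\delta_{j_i}\ge l\delta_{j_*}.$$
*Equality holds only if $p=l$, all $j_i=j_*$, and all signs are $+$.*

*Proof.* The function $j\mapsto\delta_j=\sqrt{\omega+j\lambda}-\sqrt\omega$ is increasing, strictly concave, and zero at $0$. So it is strictly subadditive. If $S$ is infinite, take $l=1$ and any $j_*\in S\setminus\{0\}$.

If $S$ is finite, take $j_*=\max S$, which is positive by Lemma 5.1, and any $l$. For $0<j\le j_*$ we have $\delta_j\ge j\delta_{j_*}/j_*$, with equality only for $j=j_*$. Since $\sum j_i\ge n$, with equality only if all signs are $+$, the claim follows. ∎

Discarding finitely many $n$, we assume $\omega_{-n}\le-1$ for $n\in\mathcal N$. We set
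$$k_n=\sqrt{-\omega_{-n}},\qquad\alpha_n(z)=(2z+1)\kappa+l\delta_{j_*},$$
and define $z_n$ by $\alpha_n(z_n)=ik_n$. Then
$$\operatorname{Re}z_n<0<\operatorname{Im}z_n. \tag{5.5}$$
For fixed $n$, the numbers $\kappa$, $\delta_{j_*}$, $k_n$ and $z_n$ are bounded uniformly in $N$. So we may choose first finitely many $n$, then $K$, and then $N$.

Proposition 1.2 follows from Lemmas 6.1 and 7.1.

## §6 Codimension of $Y$: profiles without zeros

**Lemma 6.1.** *There is a constant $D'$ such that, for every $q$ and all large $N$ for which $f_0$ has no zeros, $\operatorname{codim}Y\ge q-D'$.*

*Proof.* Fix a subset $\mathcal N_q\subset\mathcal N$ with $q$ elements. Fix a large $K$ with $K>4(\kappa+l\delta_{j_*})$ for all $n\in\mathcal N_q$, and take $N$ large.

*Step 1: adjoint solutions.* We use the following fundamental solutions of $-\Delta+\nu$:
$$G_\nu(r)=\begin{cases}\frac1{2\pi}K_0(\sqrt\nu\,r),&\nu>0,\\ -\frac1{2\pi}\log r,&\nu=0,\\ -\frac i4H_0^-(\sqrt{-\nu}\,r),&\nu<0.\end{cases}$$
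Let $\mathcal G$ act on the $j$-th harmonic by convolution with $\operatorname{diag}(G_{\omega_j},G_{\omega_{-j}})$. It is a right inverse of $\operatorname{diag}(P,P^t)$. It is essential that both components use $H_0^-$.

For $a>0$ and $|\nu|\ge c>0$, the free resolvent estimates of [Ag] give
$$\|G_\nu*f\|_{H^i_{-a}}\le C|\nu|^{(i-1)/2}\|f\|_{L^2_a},\qquad i=0,1.$$
At most one $j$ has $|\omega_j|<\lambda/2$. For bounded $\nu$ there are constants $c_\nu$ such that, uniformly in $\nu$,
$$G_\nu-c_\nu=O(1+|\log r|),\qquad G_\nu'=O(1+r^{-1}).$$
So $\mathcal G$ is the sum of an operator of rank at most $2$ and an operator bounded from $L^2_a$ to $H^{1/2}_{-a}$ uniformly in $N$. Commuting with derivatives and interpolating, we also have $\mathcal G:H^s_a\to H^{s+1/2}_{-a}$ for all $s\ge0$.

By (5.1), $\mathcal GV$ is compact on $(L^2_{-1})^2$. On a subspace of codimension at most $2$ of $\ker(1-\mathcal GV)$, the $H^{1/2}_{-1/2}$ norm is uniformly bounded by the $L^2_{-1}$ norm. Hence $\dim\ker(1-\mathcal GV)\le D'$, with $D'$ independent of $N$ and $q$.

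For $n\in\mathcal N_q$, choose $m_n\in\mathbb Z$ such that
$$\int_0^{2\pi}|f_0|^{2z_n}\bar f_0\,(f_{j_*}/f_0)^l\,e^{im_n\theta}\,d\theta\ne0. \tag{6.1}$$
This is possible because $f_{j_*}\not\equiv0$. For $t\in\mathbb C^q$ set
$$\psi^0=\sum_{n\in\mathcal N_q}t_ne^{-in\tau}J_{m_n}(k_nr)e^{im_n\theta},$$
so that $P\psi^0=0$. By the Fredholm alternative, the equation
$$\Psi={}^t(\psi^0,0)+\mathcal GV\Psi \tag{6.2}$$
has a solution, depending linearly on $t$, for $t$ in a subspace of dimension at least $q-D'$. Iterating (6.2) gives $\Psi\in H^s_{-a}$ for all $s$ and all $a>0$, and $\Psi$ solves (2.3).

By Lemma 2.1 it remains to show that $\Lambda_\Psi\ne0$ whenever $t\ne0$.

*Step 2: splitting the FGR integral.* Suppose $t\ne0$ and $\Lambda_\Psi=0$. The function
$$\mathcal M(z)=\int|U|^{2z}(\bar U\psi+U\tilde\psi)\,d\tau\,dx$$
is holomorphic for $\operatorname{Re}z>0$. It vanishes for real $z>\gamma$, because then $s^z\in\mathcal B_\gamma$. So $\mathcal M\equiv0$.

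Let $n$ be the largest index with $t_n\ne0$. Choose $k'\in[0,k_n)$ with $k'\ge k_{n'}$ for all other $n'$ such that $t_{n'}\ne0$. Set
$$\psi^+=\tfrac12t_ne^{-in\tau}H^+_{m_n}(k_nr)e^{im_n\theta}.$$
By Lemma 5.2, $r^{1/2}e^{\kappa r}U\to f_0$ uniformly. So $U\ne0$ for $r\ge R-1$, if $R$ is large. We write $\mathcal M=\mathcal M_0+\mathcal M_1+\mathcal M_2$, where $\mathcal M_0$ is the integral over $r\le R$ and
$$\mathcal M_1=\int_{r\ge R}|U|^{2z}\big(\bar U(\psi-\psi^+)+U\tilde\psi\big),\qquad \mathcal M_2=\int_{r\ge R}|U|^{2z}\bar U\psi^+.$$

We use the theorem of Atiyah [At] and Bernstein & Gelfand [BG]: *if $\rho\ge0$ is real analytic and not identically zero on a connected analytic manifold, then on each relatively compact open set $\rho^z$ extends from $\operatorname{Re}z>0$ to a meromorphic family of distributions on $\mathbb C$, with poles only at negative rational numbers.* By Lemma 3.4 it applies to $\rho=|U|^2$. Since $\Psi$ is smooth and $U\neq0$ near $r=R$, the function $\mathcal M_0$ extends holomorphically to $\operatorname{Im}z>0$.

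The next lemma is proved in §9.

**Lemma 6.2.** *For a suitable large $R$, the function $\mathcal M_1$ extends holomorphically to the region*
$$\operatorname{Im}\big((2z+1)\kappa\big)>k',\qquad\operatorname{Re}\big((2z+1)\kappa\big)>-K/4.$$

This region contains the half line $z_n+[0,\infty)$.

*Step 3: the singularity of $\mathcal M_2$.* For large $r$ set $v=U/U_0-1$. Then
$$|U|^{2z}\bar U=|U_0|^{2z}\bar U_0(1+v)^z(1+\bar v)^{z+1}.$$
By Lemma 5.2,
$$v=\sum_{j\in S_K\setminus\{0\}}e^{ij\tau}e^{-\delta_jr}B_j/B_0+O(r^{1/2}e^{-(K-\kappa)r}).$$
Expand $(1+v)^z(1+\bar v)^{z+1}$ to a sufficiently high finite order. By Lemma 5.3 its $n$-th harmonic is
$$e^{-l\delta_{j_*}r}\Big[\binom zl(f_{j_*}/f_0)^l+o(1)\Big],$$
uniformly in $\theta$ and locally uniformly in $z\in\mathbb C$. Since $\alpha_n(z)-ik_n=2\kappa(z-z_n)$, integration in $\tau$ and $\theta$ gives
$$\mathcal M_2(z)=\int_R^\infty e^{-2\kappa(z-z_n)r}r^{-z}\big(c(z)+o(1)\big)\,dr.$$
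Here $c$ is continuous. Also $c(z_n)\ne0$, by (6.1) and because $\binom zl$ has only real zeros.

Thus $\mathcal M_2$ is holomorphic for $\operatorname{Re}z>\operatorname{Re}z_n$. For $z=z_n+\varepsilon$ with $\varepsilon\searrow0$, rescaling $r$ and using (5.5) and dominated convergence, we obtain
$$\mathcal M_2(z)=(2\kappa\varepsilon)^{z-1}\big(c(z_n)\Gamma(1-z_n)+o(1)\big).$$
This is unbounded. But by analytic continuation $\mathcal M_2=-\mathcal M_0-\mathcal M_1$ on $z_n+(0,\infty)$, and the right hand side is holomorphic at $z_n$. This contradiction proves Lemma 6.1. ∎

## §7 Codimension of $Y$: profiles with zeros

**Lemma 7.1.** *For all large $N$ for which $f_0$ has a zero, $\operatorname{codim}Y=\infty$.*

*Proof.* Fix one $n=lj_*\in\mathcal N$ and write $k=k_n$. Choose an integer $a_0>\max(\gamma,l)$ such that $a_0\delta_1>l\delta_{j_*}$ for all $N$. Fix a large $K>\alpha_n(a_0+1)$ and take $N$ large. For $a\in(a_0,a_0+\frac12)$ set
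$$\alpha=\alpha_n(a),\qquad\eta=\sqrt{\alpha^2+k^2},\qquad\Phi_a(u,v)=|u|^{2a-2l}u^{l+1}\bar v^l.$$

The map $u\mapsto|u|^{2a}u$ is of class $C^{a_0}$ on $\mathbb C$, and its derivatives of order $p\le a_0$ are $O(|u|^{2a+1-p})$. So we can expand it at $U_0$, also where $U_0$ vanishes. Since $U-U_0=O(e^{-(\kappa+\delta_1)r})$, Lemmas 5.2 and 5.3 give, for $r\ge1$ and some $\varepsilon>0$,
$$(|U|^{2a}U)_{-n}=\binom al r^{-a-1/2}e^{-\alpha r}\Phi_a(B_0,B_{j_*})+O(e^{-(\alpha+\varepsilon)r}). \tag{7.1}$$

The next lemma is proved in §10.

**Lemma 7.2.** *There is a finite nonempty set of distinct pairs $(\theta_i,\xi_i)\in\mathbb T\times\mathbb R$ such that, as $r\to\infty$ with $m/r$ in a compact subset of $(0,\infty)$,*
$$\int_0^{2\pi}e^{-im\theta}\Phi_a(B_0,B_{j_*})\,d\theta=\sum_ie^{-im(\theta_i+\xi_ir^{-1/2})}r^{-p_i}\big(T_i(m/r)+o(1)\big).$$
*The real numbers $p_i$ and the continuous functions $T_i$ depend on $a$. For $a$ outside a discrete subset of $(a_0,a_0+\frac12)$, all $T_i(\eta)$ are nonzero.*

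Call $a$ admissible if it lies outside this discrete set. We show that no nontrivial finite linear combination $g$ of admissible powers belongs to $Y$. This will prove Lemma 7.1. Let $s^a$ be the lowest power in $g$; we may assume its coefficient is $1$. Define
$$I_m(f)=\int_{\mathbb R^2}f\,J_m(kr)e^{-im\theta}\,dx.$$

We recall two facts from [Wa, §8.4 and §8.7]. Set
$$\phi(\varrho)=\sqrt{1-k^2\varrho^2}-\operatorname{arccosh}\frac1{k\varrho}\quad\text{for }k\varrho\le1,\qquad\phi(\varrho)=0\quad\text{for }k\varrho\ge1.$$
Then $|J_m(km\varrho)|\le e^{m\phi(\varrho)}$ for all $\varrho>0$. Moreover, as $m\to\infty$, locally uniformly for $0<k\varrho<1$,
$$J_m(km\varrho)\sim(2\pi m)^{-1/2}(1-k^2\varrho^2)^{-1/4}e^{m\phi(\varrho)}.$$
Since $\phi'=\sqrt{\varrho^{-2}-k^2}$ on this interval, $\phi(\varrho)-\alpha\varrho$ has a unique maximum, which is nondegenerate and is attained at $\varrho=1/\eta$. Set $E_m=e^{m(\phi(1/\eta)-\alpha/\eta)}$. The upper bound on $J_m$ gives
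$$I_m(f)=O(E_me^{-cm})\quad\text{for some }c>0,\ \text{ if }f\in L^2_b\text{ with }b>\alpha. \tag{7.2}$$

Suppose $g\in Y$, with corresponding solution $w$. Then
$$(g(|U|^2)U)_{-n}=(-\Delta-k^2)w_{-n}-(V_1w+V_2\bar w)_{-n}.$$
The first term on the right is annihilated by $I_m$. By (5.1), estimate (7.2) applies to the second. It applies also to the higher powers in $g$ and to the remainder in (7.1). Therefore
$$\mathcal I_m:=I_m\big(1_{r\ge1}r^{-a-1/2}e^{-\alpha r}\Phi_a(B_0,B_{j_*})\big)=O(E_me^{-cm}). \tag{7.3}$$

We now compute $\mathcal I_m$ by Laplace's method. Up to $O(E_me^{-cm})$, only a small neighborhood of $r/m=1/\eta$ contributes. There we use Lemma 7.2 and put $r=m/\eta+s\sqrt m$. For fixed $s$,
$$mr^{-1/2}=\sqrt{\eta m}-\tfrac12\eta^{3/2}s+o(1).$$
The normalized integrands are dominated by a Gaussian in $s$, and the Fourier transform of a Gaussian has no zeros. Hence
$$\mathcal I_m=E_m\sum_im^{\frac12-a-p_i}e^{-i(m\theta_i+\xi_i\sqrt{\eta m})}\big(c_i+o(1)\big),\qquad c_i\ne0.$$

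The Cesàro means of $e^{i(m\theta+\xi\sqrt m)}$ tend to $0$ unless $(\theta,\xi)=(0,0)$ in $\mathbb T\times\mathbb R$. So, with $p=\min_ip_i$, the Cesàro means of $|m^{a+p-1/2}\mathcal I_m/E_m|^2$ tend to $\sum_{p_i=p}|c_i|^2>0$. This contradicts (7.3). ∎

## §8 Proofs of Lemmas 3.1, 3.2, 3.3 and 3.4

*Proof of Lemma 3.1.* We use the division argument of Malgrange [Ma]. Write
$$\widehat v(\zeta)=\int e^{\zeta\cdot x}v(x)\,dx,\qquad p(\zeta)=\nu-\zeta\cdot\zeta,\qquad\zeta\in\mathbb C^2.$$
For a coordinate vector $\mathbf e_i$ we have $p(\zeta+z\mathbf e_i)=p(\zeta)-2\zeta_iz-z^2$. By Jensen's formula, the coefficients of a quadratic polynomial are bounded by $C_\varepsilon$ times the geometric mean of its modulus on $|z|=\varepsilon$. If $h$ is holomorphic, $\log|h|$ is subharmonic. Hence
$$(1+|\zeta|+|p(\zeta)|)\,|h(\zeta)|\le C_\varepsilon\sum_{i=1}^2\int_0^{2\pi}|(ph)(\zeta+\varepsilon e^{i\vartheta}\mathbf e_i)|\,d\vartheta. \tag{8.1}$$

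Take $\nu=\omega_j$ and $h=\widehat w_j$. The factor on the left is at least $c(1+|\zeta|+|j|^{1/2})$. Plancherel's theorem on $\operatorname{Re}\zeta=\xi$, for $|\xi|+\varepsilon<b$, gives
$$\|e^{\xi\cdot x}w\|_{H^{s+1/2}}+|\xi|\,\|e^{\xi\cdot x}w\|_{H^s}\le C\sup_{|\xi'-\xi|\le\varepsilon}\|e^{\xi'\cdot x}Pw\|_{H^s}, \tag{8.2}$$
with $C$ independent of $\xi$.

For (a), choose finitely many $\xi_i$ with $a<|\xi_i|<b$ such that $e^{a\langle x\rangle}/\sum_ie^{\xi_i\cdot x}$ is bounded with all its derivatives. Then sum (8.2) over these $\xi_i$, with $\varepsilon$ small.

For (b), take $s=0$ and $\varepsilon=1$. We get $|\xi|\,\|e^{\xi\cdot x}w\|_{L^2}\le C\|e^{\xi\cdot x}w\|_{L^2}$ for all $\xi$, so $w=0$. ∎

*Proof of Lemma 3.2.* This is the classical argument for Rellich type theorems, cf. [Hö]. The function $\widehat f$ is holomorphic in the tube $|\operatorname{Re}\zeta|<b$, and equals $p\widehat v$ near $\operatorname{Re}\zeta=0$. We claim that it vanishes on the part of $\{p=0\}$ inside the tube.

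For $\nu\ne0$, parametrize $\{p=0\}$ by $\zeta_1+i\zeta_2=t$ and $\zeta_1-i\zeta_2=\nu/t$. Then
$$|\operatorname{Re}\zeta|=\tfrac12\big||t|+\nu/|t|\big|.$$
So the part inside the tube is empty if $\nu\ge b^2$. Otherwise it is an annulus containing the circle $|t|=\sqrt{|\nu|}$. On that circle $\widehat f=0$: for $\nu<0$ because $\operatorname{Re}\zeta=0$ there, and for $\nu>0$ by hypothesis. For $\nu=0$ we have two discs through the origin, and $\widehat f$ vanishes on them near the origin. The claim follows.

Thus $h=\widehat f/p$ is a holomorphic extension of $\widehat v$ to the tube. By (8.1) it is bounded in $L^2$ on the planes $\operatorname{Re}\zeta=\xi$, locally uniformly for $|\xi|<b$. The Paley–Wiener theorem gives the conclusion. ∎

*Proof of Lemma 3.3.* The $H^s_a$ norm is equivalent to a weighted $\ell^2$ sum of $H^s$ norms on the sets $\mathbb T\times Q$, with $Q$ overlapping unit squares. So the usual composition estimates hold with weights.

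By (2.2), $F(U)$ is bounded in $L^2_b$ for $b<1/M$. By Lemma 3.1(a), $U$ is bounded in $H^{1/2}_a$ for $a<1/M$. The same holds for $F(U)$, since $F$ is locally Lipschitz and $F(0)=0$. A second application of Lemma 3.1(a) gives (a). Claim (b) follows from the compact embedding $H^1_a\subset L^2$, $a>0$, since (2.1) and (2.2) pass to the limit. ∎

*Proof of Lemma 3.4.* For polynomial $F$, Moser's estimate lets us iterate the previous argument. This gives $U\in H^s_a$ for all $s$. For analyticity we use a parameter argument, cf. [An].

Let $b=1/(2M)$. By Lemma 3.1(a) there is a bounded linear operator $\mathcal R:H^2_b\to H^{5/2}_{b/2}$ with $\mathcal RPw=w$ for $w\in H^4_b$. It is obtained by extending $P^{-1}$ by continuity, and by zero on the orthogonal complement of $PH^4_b$.

All monomials of $F$ have degree at least $3$. So $F$ is a continuous polynomial map from the real Hilbert space $E=H^2_{b/3}$ to $H^2_b$. Then $\Theta(w)=w-\mathcal RF(w)$ is analytic on $E$, and $\Theta'(U)$ is the identity plus a compact operator. All translates $U^y=U(\cdot+y)$, $y\in\mathbb R^3$, satisfy $\Theta(U^y)=0$.

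Choose a finite rank map $\ell$ which is injective on $\ker\Theta'(U)$. As its components we can take real and imaginary parts of pairings with products of $e^{ij\tau}$ and Hermite functions. The derivative of $(\Theta,\ell)$ at $U$ is injective with closed range. So $(\Theta,\ell)$ has an analytic local left inverse $\Xi$, and
$$U^y=\Xi(0,\ell U^y)\qquad\text{for small }y.$$
The function $y\mapsto\ell U^y$ is analytic, as one sees by moving the translation to the test functions. Hence $y\mapsto U^y$ is analytic with values in $E\subset C^0$. So $U$ is analytic. ∎

## §9 Proof of Lemma 6.2

Here $N$ is fixed, and all estimates are locally uniform in $z\in\mathbb C$. Set
$$B=r^{1/2}e^{\kappa r}U,\qquad p=(2z+1)\kappa-ik'.$$
Then $\mathcal M_1(z)=\int_R^\infty e^{-pr}Q(z,r)\,dr$, where
$$Q(z,r)=r^{\frac12-z}e^{-ik'r}\iint|B|^{2z}\big(\bar B(\psi-\psi^+)+B\tilde\psi\big)\,d\tau\,d\theta.$$
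We approximate $Q$ by functions holomorphic in the quadrants
$$\Sigma_h=\{r\in\mathbb C:\operatorname{Re}r\ge4h,\ \operatorname{Im}r\le0\},\qquad h\in\mathbb N.$$

For $|y|\le h$, the distance $|re_\theta-y|$ extends holomorphically to $\Sigma_h$ as
$$\varrho=r\sqrt{1-y_+/r}\,\sqrt{1-y_-/r},\qquad y_\pm=e^{\mp i\theta}(y_1\pm iy_2).$$
We have $|\varrho-r|\le2|y|$, so $\operatorname{Re}\varrho\ge2h$. Also
$$\operatorname{Im}(\varrho^2)=2(\operatorname{Re}r-e_\theta\cdot y)\operatorname{Im}r\le0,$$
so $\operatorname{Im}\varrho\le0$. Define
$$B^{(h)}=r^{1/2}e^{\kappa r}\sum_{j\in S_K}e^{ij\tau}\int_{|y|\le h}G_{\omega_j}(\varrho)F_j(y)\,dy.$$
Define $\widetilde B^{(h)}$ in the same way, with $e^{-ij\tau}$ and $\bar F_j$. On $\Sigma_h$,
$$|r^{1/2}e^{\kappa r}G_{\omega_j}(\varrho)|\le Ce^{2\kappa_j|y|-\delta_j\operatorname{Re}r},$$
while $F_j=O(e^{-10K|y|})$. By dominated convergence, $B^{(h)}\to f_0$ and $\widetilde B^{(h)}\to\bar f_0$ as $h\to\infty$, uniformly on $\Sigma_h$. Since $f_0$ has no zeros, the principal power $(B^{(h)}\widetilde B^{(h)})^z$ is holomorphic and uniformly bounded for $h\ge h_0$. We take $R=4h_0$.

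Next, truncate the convolutions defining $\mathcal GV\Psi$ in (6.2) to $|y|\le h$. By our choice of $H_0^-$,
$$|G_{\omega_j}(\varrho)|\le C\big(1+\big|\log|\varrho|\big|\big)\qquad\text{for }\operatorname{Re}\varrho>0,\ \operatorname{Im}\varrho\le0,$$
uniformly in $j$. By smoothness and (5.1), $\sum_j|(V\Psi)_j(y)|\le Ce^{-9K|y|}$. So the truncated function is holomorphic and of logarithmic growth on $\Sigma_h$. By the choice of $k'$, the function $e^{-ik'r}(\psi^0-\psi^+)$ is holomorphic and bounded there.

Let $Q_h$ be obtained from $Q$ by these substitutions. It is entire in $z$ and holomorphic in $r\in\Sigma_h$. The bounds above and (5.2) give
$$\begin{aligned}|Q_h|&\le C|r|^C&&\text{on }\Sigma_h,\\ |Q_h-Q_{h-1}|&\le C|r|^Ce^{-Kh}&&\text{on }\Sigma_h,\\ |Q-Q_h|&\le Ch^Ce^{-Kh}&&\text{on }[4h,4h+4].\end{aligned} \tag{9.1}$$
For $\operatorname{Re}z>0$ we have the telescoping identity
$$\begin{aligned}\mathcal M_1={}&\int_{4h_0}^\infty e^{-pr}Q_{h_0}\,dr+\sum_{h>h_0}\int_{4h}^\infty e^{-pr}(Q_h-Q_{h-1})\,dr\\&+\sum_{h\ge h_0}\int_{4h}^{4h+4}e^{-pr}(Q-Q_h)\,dr.\end{aligned}$$
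If also $\operatorname{Im}p>0$, we can turn each half line $[4h,\infty)$ into $4h-i[0,\infty)$. On the new contour,
$$|e^{-p(4h-is)}|=e^{-4h\operatorname{Re}p-s\operatorname{Im}p}.$$
Every term is then holomorphic for $\operatorname{Im}p>0$. By (9.1), the terms with index $h$ are $O(h^Ce^{-(K+4\operatorname{Re}p)h})$, locally uniformly there. So the series converge for $\operatorname{Re}p>-K/4$. ∎

## §10 Proof of Lemma 7.2

*Step 1: the zeros at scale $r^{-1/2}$.* Set $\epsilon=r^{-1/2}$. The analytic function $f_0\not\equiv0$ has finitely many zeros. Let $\theta_*$ be one of them, of order $q\ge1$.

By (5.4), $f_{0,p}$ equals $\frac1{p!}(-\partial_\theta^2/2\kappa)^pf_0$ plus a linear combination of lower derivatives of $f_0$. So (5.3) gives, in $C^\infty_{loc}$ with respect to $\xi$,
$$\epsilon^{-q}B_0(r,\theta_*+\epsilon\xi)=H(\xi)+\epsilon H_1(\xi)+O(\epsilon^2), \tag{10.1}$$
where $H_1$ is a polynomial and
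$$H=c\,e^{-\partial_\xi^2/2\kappa}\xi^q,\qquad c\ne0.$$
Thus $H$ is a rescaled Hermite polynomial, and has $q$ simple real zeros. The pairs $(\theta_i,\xi_i)$ consist of a zero of $f_0$ and a zero of the associated $H$. An expansion like (10.1) holds for $B_{j_*}$ at $\theta_*$, with a rescaled Hermite polynomial of some degree $q'\ge0$.

Let $\chi$ be a smooth cutoff with small support, equal to $1$ near $0$, and set
$$\chi_i=\chi\big((\theta-\theta_i)/\epsilon-\xi_i\big).$$
On the support of $1-\sum\chi_i$ we have $B_0\ne0$ and $|\partial_\theta^pB_0|\le C_p\epsilon^{-p}|B_0|$, for large $r$. For $|\theta-\theta_*|\le C\epsilon$ this follows from (10.1). For $C\epsilon\le|\theta-\theta_*|\ll1$ it follows from
$$|B_0|\gtrsim|\theta-\theta_*|^q,\qquad|\partial_\theta^pB_0|\lesssim|\theta-\theta_*|^{q-p}.$$
Elsewhere $|B_0|\gtrsim1$. So the $p$-th derivative of $(1-\sum\chi_i)\Phi_a(B_0,B_{j_*})$ is $O(\epsilon^{-p})$. Since $m\approx\epsilon^{-2}$, integration by parts shows that this term contributes $O(r^{-\infty})$.

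*Step 2: the zeros at scale $r^{-1}$.* On the support of $\chi_i$, put $\theta=\theta_i+\epsilon\xi_i+\epsilon^2y$. By (10.1), locally uniformly in $y$,
$$\epsilon^{-q-1}B_0\to c_0(y-y_0),\qquad\epsilon^{-q''}B_{j_*}\to\ell(y).$$
Here $c_0\ne0$, $y_0\in\mathbb C$, $q''\in\{q',q'+1\}$, and $\ell$ is a nonzero polynomial of degree at most $1$.

On this support the $p$-th $y$-derivatives of both left hand sides are $O(\langle y\rangle^{1-p})$. Also $|\epsilon^{-q-1}B_0|\gtrsim|y|$ for $|y|\ge C$. Hence $\chi_i\Phi_a(B_0,B_{j_*})$, divided by a power of $\epsilon$, converges locally uniformly, and for $|y|\ge C$ its derivatives are uniformly $O(|y|^{2a+1-p})$. Integration by parts in $|y|\ge C$ shows that the Fourier transforms converge locally uniformly away from frequency $0$.

This proves the asymptotic formula. Up to a nonzero factor, and after a translation in $y$,
$$T_i(\eta)=\int e^{-i\eta y}(y^2+s^2)^{a-l}W(y)\,dy,\qquad s=|\operatorname{Im}y_0|,$$
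in the sense of distributions. The polynomial $W\ne0$ does not depend on $a$.

*Step 3: nonvanishing.* Set $\nu=a-l+\frac12$. Basset's formula [Wa, §6.16] and analytic continuation in $\nu$ give, for $\eta>0$,
$$\int e^{-i\eta y}(y^2+s^2)^{\nu-\frac12}dy=\frac{2\sqrt\pi}{\Gamma(\frac12-\nu)}\Big(\frac{2s}\eta\Big)^\nu K_\nu(s\eta).$$
For $s=0$ the right hand side is to be read as $\sqrt\pi\,\Gamma(\nu)(2/\eta)^{2\nu}/\Gamma(\frac12-\nu)$. We insert the power series of $K_\nu$ and apply $W(i\partial_\eta)$. This gives
$$T_i(\eta)=\eta^{-2\nu-\deg W}A_1(a,\eta)+A_2(a,\eta). \tag{10.2}$$
The functions $A_1$ and $A_2$ are entire in $\eta$ and holomorphic in $a$ wherever $\nu\notin\mathbb Z$. Moreover $A_1(a,0)\ne0$ for nonreal $a$.

Substitute $\eta=\sqrt{\alpha_n(a)^2+k^2}$. The result is analytic for $a\in(a_0,a_0+\frac12)$, so it is enough to show that it is not identically zero. Suppose it is. Continue the identity through $\operatorname{Im}a>0$ to a punctured neighborhood of the point $(a,\eta)=(z_n,0)$ on the curve $\eta^2=\alpha_n(a)^2+k^2$.

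Near this point $\eta$ is a local coordinate, and $A_1\ne0$ by (5.5). Then (10.2) shows that $\eta^{-2\nu}$ is single valued. But a turn around $\eta=0$ multiplies it by $e^{-4\pi i\nu}$, which differs from $1$ because $\nu$ is not real. This contradiction proves Lemma 7.2, and completes the proofs of Proposition 1.2 and Theorem 1.1. ∎
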